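\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage[parfill]{parskip}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\md}[1]{\mathrm{mod}(#1)}
\newcommand{\tors}[1]{\mathbf{tors}(#1)}
\newcommand{\filt}{\mathrm{filt}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
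\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathfrak{D}}

\title{Torsion pairs over 2-Calabi--Yau tilted algebras via the attractor quiver}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\def\theequation{\Alph{equation}}

\begin{abstract}
We prove Demonet's conjecture, the second brick-Brauer--Thrall conjecture and Enomoto's semibrick conjecture for all 2-Calabi--Yau tilted algebras. This includes all finite-dimensional Jacobian algebras, with no restriction on loops, 2-cycles or the potential. To such an algebra we attach a finite quiver without loops or 2-cycles, which may have more vertices than the algebra has simple modules. Over the complex numbers, we show that every iterated mutation of the algebra is a composition of ordinary mutations of this quiver, and that there are finitely many torsion pairs exactly when the quiver has cluster type ADE.
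\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a finite-dimensional algebra over an algebraically closed field $k$, and let $\tors{A}$ be the lattice of torsion pairs in $\md{A}$. This lattice is finite precisely when $A$ has finitely many bricks, and it is then described by $\tau$-tilting theory \cite{AIR,DIJ}. To reach the infinite case, Angeleri H\"ugel, Laking and Sentieri parametrised $\tors{A}$ by maximal rigid sets in the Ziegler spectrum, matched bricks with certain indecomposable pure-injective modules \cite{ALS1}, and developed a mutation theory for these sets \cite{ALS2}.

A central open question is what makes $\tors{A}$ infinite. Three conjectures predict that an infinite lattice is always accompanied by a continuous family of modules. If $\tors{A}$ is infinite, then according to the second brick-Brauer--Thrall conjecture there are infinitely many bricks of one dimension \cite{Mou,STV}, according to Enomoto there is an infinite semibrick \cite{Eno}, and according to Demonet some rational point lies outside the $g$-vector fan \cite{Dem}. Recent work of Asai \cite{Asa26} and of Mousavand and Paquette \cite{MP} shows that the last conjecture implies the other two. Positive results concern particular classes, such as special biserial algebras \cite{STV} and algebras with Krull--Gabriel dimension \cite{Sch}.

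We do not settle these conjectures for arbitrary algebras. We settle them for the class from which $\tau$-tilting theory arose: the endomorphism algebras of cluster tilting objects in Hom-finite 2-Calabi--Yau triangulated categories. For Jacobian algebras of non-degenerate potentials, mutation follows the rule of Fomin and Zelevinsky, and Demonet's conjecture was proved by Haerizadeh and Yurikusa \cite{HY}. In general, loops and 2-cycles occur and that rule fails, cf.~\cite{BIRS}. We show that it is restored on a larger quiver. The only property of these algebras that we use is the following, where $\hom$ and $\ext$ denote the dimensions of $\Hom_A$ and $\Ext^1_A$.

{\bf Definition.} The algebra $A$ is \emph{numerically Calabi--Yau} if there is a bilinear form $\omega$ on the Grothendieck group of $\md{A}$ such that, for all $X,Y\in\md{A}$,
\begin{equation}\label{CY}
\omega(X,Y)=\hom(X,Y)-\ext(X,Y)-\hom(Y,X)+\ext(Y,X).
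\end{equation}

Every 2-Calabi--Yau tilted algebra has this property by a theorem of Palu \cite[\S3]{Pal}. By \cite{Ami}, so does every finite-dimensional Jacobian algebra.

{\bf Theorem A} (Theorem~\ref{thm: main} and Corollary~\ref{cor: A})
The following are equivalent for a numerically Calabi--Yau algebra $A$.
\begin{enumerate}
\item[(a)] The lattice $\tors{A}$ is finite.
\item[(b)] The $g$-vector fan of $A$ contains every rational point.
\item[(c)] There are finitely many bricks in each dimension.
\item[(d)] Every semibrick in $\md{A}$ is finite.
\item[(e)] Every maximal rigid set in the Ziegler spectrum has finitely many mutable points.
\end{enumerate}

The starting point is an inequality. A module of class $d$ which is stable close to the \emph{attractor point} $\omega(-,d)$ must be a subquotient of $A$ (Proposition~\ref{prop: attractor}). Hence only finitely many classes $d$ carry such modules. Taken with suitable multiplicities, they are the vertices of a quiver $Q_A$ without loops or 2-cycles, the \emph{attractor quiver}. Evaluation at these classes embeds the space of stability conditions of $A$ as a linear subspace $V$ of the space which contains the cluster chambers of $Q_A$.

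{\bf Theorem B} (Theorem~\ref{thm: unfolding})
Let $A$ be numerically Calabi--Yau, and assume that $k=\C$ or that $\tors{A}$ is finite.
\begin{enumerate}
\item The cone of every 2-term silting complex obtained from $A$ by 2-term mutations is the intersection of $V$ with a cluster chamber of $Q_A$. Each of these mutations corresponds to a composition of quiver mutations at pairwise non-adjacent vertices.
\item The lattice $\tors{A}$ is finite if and only if $Q_A$ is mutation equivalent to a disjoint union of Dynkin quivers.
\end{enumerate}

By \cite[Thm.~4.1]{AIR}, part (1) says that the mutations of a cluster tilting object in any complex Hom-finite 2-Calabi--Yau triangulated category are governed by a skew-symmetric cluster algebra. We also obtain that a finite-dimensional Jacobian algebra with symmetric Gabriel quiver always has finitely many torsion pairs (Corollary~\ref{cor: symmetric}). For contraction algebras this is known from \cite{Aug}, and \cite{Dav} contains related results on BPS invariants.

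The description of wall-crossing by data at attractor points is due to Kontsevich and Soibelman \cite{KS}, and the link between scattering diagrams and stable modules is due to Bridgeland \cite{Bri}. We depend on the results of Gross, Hacking, Keel and Kontsevich \cite{GHKK} and on the finite type classification \cite{FZ}. For certain algebras with loops, polynomial wall functions were obtained in \cite{LM}.

Section 2 recalls the background. The attractor quiver is constructed in Section 3, and Section 4 treats algebras with two simple modules. Theorems A and B are proved in Sections 5 and 6, respectively.

\section{Preliminaries}

\subsection{Notation.}
The algebra $A$ is basic, with simple modules $S_1,\dots,S_n$ and projective covers $P_1,\dots,P_n$. We write $N=\Z^n$ for the Grothendieck group of $\md{A}$ and $M_\R=\Hom(N,\R)$. A projective module $P$ gives the element $[P]=\hom(P,-)$ of $M_\R$.

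For a lattice $L=\Z^I$, we denote by $L^+$ the set of non-zero vectors with non-negative entries. The \textbf{degree} $|e|$ of $e\in L^+$ is the sum of its entries, and $e^\perp$ is the set of real functionals vanishing on $e$. A point of $e^\perp$ is \textbf{general} if the only vectors of $L$ on which it vanishes are proportional to $e$.

\subsection{Stability and the $g$-vector fan.}
Let $\theta\in M_\R$. A module $X$ is \textbf{$\theta$-semistable} if $\theta(X)=0$ and $\theta\le 0$ on all submodules of $X$. These modules form a wide subcategory $\W_\theta$, whose simple objects are the \textbf{$\theta$-stable} modules. We call $B$ \textbf{stable} if it is $\theta$-stable for some $\theta$. In that case $\Theta_B=\{\theta\mid B\in\W_\theta\}$ is a rational polyhedral cone spanning $[B]^\perp$, and $B$ is stable throughout its relative interior.

Let $\overline{\T}_\theta$ (resp.~$\T_\theta$) consist of the modules whose non-zero quotients have $\theta\geq0$ (resp.~$\theta>0$). Let $\overline{\F}_\theta$ (resp.~$\F_\theta$) consist of those whose non-zero submodules have $\theta\leq 0$ (resp.~$\theta<0$). Then $(\overline{\T}_\theta,\F_\theta)$ and $(\T_\theta,\overline{\F}_\theta)$ are torsion pairs, and $\W_\theta=\overline{\T}_\theta\cap\overline{\F}_\theta$.

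For a 2-term complex of finitely generated projectives $X=(X^{-1}\to X^0)$, set $[X]=[X^0]-[X^{-1}]$, $HX=H^0(X)$ and $KX=H^{-1}(\nu X)$, where $\nu$ is the Nakayama functor. For every module $Z$ and every 2-term complex $Y$, Auslander--Reiten duality gives
\begin{equation}\label{AR}
[X](Z)=\hom(HX,Z)-\hom(Z,KX),\qquad \dim\Hom(X,Y[1])=\hom(HY,KX).
\end{equation}
We put $\varepsilon(X,Y)=\hom(HY,KX)+\hom(HX,KY)$. Thus $X$ is presilting if and only if $\varepsilon(X,X)=0$.

The classes of the indecomposable summands of a basic 2-term presilting complex $U$ span a simplicial cone $C(U)$, of dimension $|U|$ equal to the number of summands. This cone determines $U$, and these cones form the \textbf{$g$-vector fan}. The fan is finite if and only if $\tors{A}$ is finite, if and only if there are finitely many bricks, and it is then complete \cite{AIR,DIJ}. One says that $A$ is \textbf{$E$-finite} if the fan contains all rational points.

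\begin{theorem}[\cite{Jas,BST,Asa21}]\label{thm: reduction}
Let $\theta$ lie in the relative interior of $C(U)$.
\begin{enumerate}
\item There is an equivalence $\W_\theta\simeq\md{A_U}$ for a basic algebra $A_U$ with $n-|U|$ simple modules.
\item Near $\theta$, the $g$-vector fan of $A$ is the preimage of that of $A_U$ under the surjective map which restricts functionals to $K_0(\W_\theta)$. For $\eta$ near $\theta$, the $\eta$-stable modules are the objects of $\W_\theta$ which are stable for the restriction of $\eta$.
\item Let $|U|=n-1$. The two silting complements $X^\pm$ of $U$ can be labelled so that $HX^\pm\in\overline{\T}_\theta$, $KX^+\in\F_\theta$ and $KX^-\in\overline{\F}_\theta$. The largest semistable quotient of $HX^+$ is the indecomposable projective object of $\W_\theta$. The largest semistable submodule of $KX^-$ is the indecomposable injective object.
\end{enumerate}
\end{theorem}

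By (2), the algebra $A_U$ is $E$-finite whenever $A$ is. It also inherits \eqref{CY}, because $\W_\theta$ is closed under extensions.

In the situation of (3), let $B$ be the simple object of $\W_\theta$. We call $c_B=\dim A_U$ the \textbf{weight} of $B$. It depends only on the category $\W_\theta=\filt(B)$ of modules filtered by $B$. From (3) and \eqref{AR} we get
\begin{equation}\label{weight}
c_B=\varepsilon(X^+,X^-)\qquad\text{and}\qquad [X^+](B)=1.
\end{equation}
In particular, $[B]$ is a primitive vector.

\subsection{Wall-crossing groups.}
We follow \cite{KS,GHKK}. Let $L=\Z^I$, with $I$ finite, carry an integral skew-symmetric form $\omega$, and write $\alpha_e=\omega(-,e)$. Let $G_L$ be the exponential group of the pro-nilpotent Lie algebra
\[\prod_{e\in L^+}\C z^e,\qquad [z^a,z^b]=\omega(a,b)z^{a+b}.\]
A real functional $\theta$ splits this Lie algebra into three subalgebras according to the sign of $\theta(e)$. Every $g\in G_L$ therefore factors uniquely as $g=g^\theta_+\,g^\theta_0\,g^\theta_-$. We set $\Supp(g)=\{\theta\mid g_0^\theta\ne1\}$. For fixed $m$ and all $\eta$ close enough to $\theta$, uniqueness gives
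\begin{equation}\label{local}
g_0^\eta\equiv(g_0^\theta)_0^\eta\quad\text{modulo degrees}>m.
\end{equation}
The \textbf{initial datum} $\ini(g)$ is the series whose coefficient at $z^e$ is that of $\log g_0^{\alpha_e}$.

Let $\pi\colon L'\to L$ be a linear map which preserves the forms and sends $L'^+$ into $L^+$. Together with a character $t\colon L'\to\C^\times$, it induces homomorphisms $\pi_t$ of Lie algebras and of groups, given by $z^e\mapsto t(e)z^{\pi e}$. We write $\pi^*\theta=\theta\circ\pi$.

\begin{lemma}\label{lem: initial}
\begin{enumerate}
\item For $\theta\in e^\perp$ close to $\alpha_e$, the series $\ini(g)$ and $\log g_0^\theta$ have the same coefficient at $z^e$.
\item The element $g$ is determined by $\ini(g)$.
\item We have $(\pi_tg)^\theta_0=\pi_t(g_0^{\pi^*\theta})$ and $\ini(\pi_tg)=\pi_t\,\ini(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $a+b=e$ and $\alpha_e(a)=0$, then $\omega(a,b)=0$. So the coefficient of $z^e$ in the logarithm is additive on the subgroup supported on the kernel of $\alpha_e$. Now apply \eqref{local}.

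(2) Let $z^e$ be a term of least degree at which $\log g$ and $\log h$ differ. Terms of degree $|e|$ are central modulo higher degrees, and $\alpha_e(e)=0$. Hence $\ini(g)$ and $\ini(h)$ differ at $z^e$ by the same amount.

(3) The first formula follows from uniqueness of the factorisation. It implies the second, as $\pi^*\alpha_{\pi e}=\alpha_e$.
\end{proof}

Set $\E(e)=\exp\sum_{j\ge1}(-1)^{j-1}z^{je}/j^2$. These elements satisfy the pentagon identity
\begin{equation}\label{pentagon}
\E(a)\E(b)=\E(b)\E(a+b)\E(a)\qquad\text{if }\omega(a,b)=1.
\end{equation}
A \textbf{wall} is a triple $(\Theta,e,c)$, where $e\in L^+$, $\Theta$ is a rational polyhedral cone spanning $e^\perp$, and $c$ is a positive rational number. A \textbf{positive diagram} is a collection of walls with finitely many for each $e$.

Along a generic path we multiply, from left to right, the elements $\E(e)^{\pm c}$ of the walls crossed. The sign is $+$ when the value at $e$ increases. The diagram is \textbf{consistent} if this product is trivial for all loops, modulo every degree. The \textbf{element} of a consistent diagram is the product along a path from the negative to the positive orthant.

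\begin{lemma}\label{lem: support}
Let $g$ be the element of a consistent positive diagram. Then $\Supp(g)$ is the union of the walls. For the trivial character $1$, we have $\Supp(\pi_1g)=(\pi^*)^{-1}\Supp(g)$.
\end{lemma}
\begin{proof}
Fix $\theta$ and $m$. Compute $g$ along a generic line in direction $(1,\dots,1)$ which passes very close to $\theta$. This shows that, modulo degrees $>m$, the factor $g_0^\theta$ is a product of elements $\E(e)^c$ of walls containing $\theta$. If $\theta$ is general in some $e^\perp$, every wall containing $\theta$ contributes.

A non-empty product of this kind is non-trivial, because its terms of least degree have positive coefficients. The same is true of its image under $\pi_1$, and taking $m$ large proves the second claim. For the first, note that any point of a wall $(\Theta,e,c)$ is a limit of general points $\eta$ of that wall. For these, $g_0^\eta$ is non-trivial modulo degrees $>|e|$, so \eqref{local} applies.
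\end{proof}

\subsection{Cluster scattering diagrams.}
The form on $L=\Z^I$ defines a quiver $Q$ with $\max(\omega(e_j,e_i),0)$ arrows from $i$ to $j$. The \textbf{cluster chambers} of $Q$ are the $g$-vector cones of its clusters. Each has the form $\{\theta\mid\theta(\gamma_i)\ge0\text{ for all }i\in I\}$. Here the $c$-vectors $\gamma_i$ form a basis of $L$, and one of $\pm\gamma_i$, denoted $\gamma_i^+$, lies in $L^+$. Mutation at $j$ crosses the facet in $\gamma_j^\perp$, negates $\gamma_j$, and fixes the other $\gamma_i$ with $\omega(\gamma_i,\gamma_j)=0$.

\begin{theorem}[{\cite[Thms.~1.12, 1.13, 1.24, 2.13 and Ex.~1.15]{GHKK}}]\label{thm: GHKK}
There is a consistent positive diagram whose element $g_Q$ has the following properties.
\begin{enumerate}
\item $\ini(g_Q)=\sum_{i\in I}\log\E(e_i)$.
\item A sequence of mutations from $Q$ to $Q'$ gives a basis $(e_i')$ of $L$ with quiver $Q'$, and a bijection $T$ with $T(\Supp(g_Q))=\Supp(g_{Q'})$. The map $T$ is a composition of maps $\theta\mapsto\theta+\max(\theta(e),0)\,\alpha_e$ with $e\in L$.
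\item No wall meets the interior of a cluster chamber. At a general point $\theta$ of its facet in $\gamma_i^\perp$ we have $(g_Q)_0^\theta=\E(\gamma_i^+)$.
\item If $Q$ has two vertices and at least two arrows, then $\Supp(g_Q)$ contains infinitely many rays.
\end{enumerate}
\end{theorem}

No non-degeneracy of $\omega$ is needed here: one applies \cite{GHKK} with principal coefficients, where all walls are pulled back from $\Hom(L,\R)$.

For $J\subseteq I$, the homomorphism killing all $z^e$ not supported on $J$ respects factorisations and initial data. By Lemma~\ref{lem: initial}(2), it sends $g_Q$ to $g_{Q_J}$, where $Q_J$ is the full subquiver on $J$. Hence $\Supp(g_Q)$ contains the preimage of $\Supp(g_{Q_J})$.

\begin{theorem}[{\cite[Thm.~1.8]{FZ}}]\label{thm: FZ}
The following are equivalent: $Q$ has finitely many cluster chambers; $Q$ is mutation equivalent to a disjoint union of Dynkin quivers; no quiver mutation equivalent to $Q$ has a multiple arrow.
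\end{theorem}

We then say that $Q$ has \textbf{finite type}. In this case the cluster chambers cover the whole space, since each facet lies in two of them. So $\Supp(g_Q)$ lies in finitely many hyperplanes.

\section{The attractor quiver}

From now on $A$ is numerically Calabi--Yau, and $N$ carries the form \eqref{CY}. In this section we bound the modules which are semistable near their attractor point.

Let $d\in N^+$ be primitive. The vectors $e\in N^+$ with $|e|\le\dim A$ which are not proportional to $d$ define a finite hyperplane arrangement in $d^\perp$. Choose an open chamber $\OO_d$ of this arrangement whose closure contains $\alpha_d$. Our results hold for every such choice.

\begin{proposition}\label{prop: attractor}
Let $\theta\in\OO_d$ be general.
\begin{enumerate}
\item Every $\theta$-stable module is a subquotient of $A$. In particular, $\W_\theta=0$ if $|d|>\dim A$.
\item The category $\W_\theta$ does not depend on $\theta$. It is equivalent to the module category of a finite-dimensional algebra.
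\end{enumerate}
\end{proposition}
\begin{proof}
Take the exact sequence $0\to R\to A\to Y\to0$ with $R\in\overline{\T}_\theta$ and $Y\in\F_\theta$. Then $\theta(Y)\le0$, so $\alpha_d(Y)\le0$ by the choice of $\OO_d$.

Let $X\in\W_\theta$. Its class is a multiple of $d$, so $\omega(Y,X)\le0$. Moreover $\Hom(X,Y)=0$, and there is an exact sequence
\[0\to\Hom(Y,X)\to\Hom(A,X)\to\Hom(R,X)\to\Ext^1(Y,X)\to0.\]
By \eqref{CY} we obtain $0\ge\omega(Y,X)=\dim X-\hom(R,X)+\ext(X,Y)$. Let $W\in\W_\theta$ be the quotient of $R$ by its largest submodule in $\T_\theta$. All maps $R\to X$ factor through $W$, and therefore
\begin{equation}\label{bound}
\dim X\le\hom(W,X)\qquad\text{for all }X\in\W_\theta.
\end{equation}
Thus every simple object of $\W_\theta$ is a quotient of $W$. This proves (1) and shows that there are finitely many simple objects.

Stability of a module of dimension at most $\dim A$ is constant on $\OO_d$. So the simple objects, and hence $\W_\theta$, are independent of $\theta$.

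Finally, suppose that $X$ has simple socle in $\W_\theta$. Then $\hom(W,X)$ is at most the length of $W$, so $\dim X\le\dim A$ by \eqref{bound}. An object of maximal dimension with given simple socle has no proper essential extension, and is therefore injective. So $\W_\theta$ is a Hom-finite length category with an injective cogenerator, and (2) follows.
\end{proof}

Write $\W_d$ for this category. Let $B_i$ be its simple objects, with classes $m_id$ and projective covers $\widehat{B}_i$ in $\W_d$. We set
\[r_d=\sum_{i,j}m_im_j\,[\widehat{B}_i:B_j].\]
For a projective $A$-module $P$, the exact functor $\Hom(P,-)$ on $\W_d$ is represented by a projective object $P'$. It contains $\widehat{B}_i$ with multiplicity $m_i[P](d)$, so
\begin{equation}\label{rep}
[P']=r_d\,[P](d)\cdot d.
\end{equation}

\begin{definition}
Let $I$ be the finite set of pairs $(d,j)$ with $d\in N^+$ primitive and $1\le j\le r_d$. Define $\pi\colon\Z^I\to N$ by $e_{(d,j)}\mapsto d$, and pull back $\omega$ along $\pi$. The quiver $Q_A$ of this form is the \textbf{attractor quiver} of $A$.
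\end{definition}

The class of each simple module occurs, so $\pi$ is surjective. We use $\pi^*$ to identify $M_\R$ with a rational subspace $V\subseteq\Hom(\Z^I,\R)$. Observe that $V$ contains $\alpha_e=\pi^*\alpha_{\pi e}$ for every $e\in\Z^I$.

\begin{corollary}\label{cor: symmetric}
If $\ext(S_i,S_j)=\ext(S_j,S_i)$ for all $i,j$, then $\tors{A}$ is finite.
\end{corollary}
\begin{proof}
Here $\omega=0$, so any chamber can serve as $\OO_d$. By Proposition~\ref{prop: attractor}, all stable modules have dimension at most $\dim A$. By Theorem~\ref{thm: reduction}, the facets of all maximal cones of the $g$-vector fan then lie in finitely many hyperplanes. So the fan is finite.
\end{proof}

\section{Algebras with two simple modules}

We now determine the walls and weights of an $E$-finite algebra with two simple modules. These will be the local models in the next section. We use a numerical substitute for the suspension of a 2-Calabi--Yau category; compare the duality for the $E$-invariant in \cite{DWZ}.

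\begin{lemma}\label{lem: dagger}
There is an additive permutation $X\mapsto X^\dagger$ of the homotopy classes of 2-term complexes such that $P[1]^\dagger=P$ for every projective module $P$, and
\[[X^\dagger]=\omega(HX,-)-[X],\qquad\varepsilon(X^\dagger,Y^\dagger)=\varepsilon(X,Y).\]
\end{lemma}
\begin{proof}
Write $X$ as the sum of the minimal projective presentation of $Z=HX$ and a complex $P[1]$. Let $I^0\to I^1$ be the minimal injective copresentation of $Z$, and put
\[X^\dagger=(\nu^{-1}I^0\to\nu^{-1}I^1)\oplus P.\]
This is an additive permutation with $KX^\dagger=HX$. For a simple module $S$, minimality gives
\[[X](S)=\hom(Z,S)-\ext(Z,S)-\hom(P,S),\qquad[X^\dagger](S)=\ext(S,Z)-\hom(S,Z)+\hom(P,S).\]
The sum is $\omega(Z,S)$, which proves the first formula. With $Z'=HY$, we deduce from \eqref{AR} that
\begin{align*}
\varepsilon(X,Y)&=\hom(Z,Z')+\hom(Z',Z)-[X](Z')-[Y](Z),\\
\varepsilon(X^\dagger,Y^\dagger)&=\hom(Z,Z')+\hom(Z',Z)+[X^\dagger](Z')+[Y^\dagger](Z).
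\end{align*}
The difference is $\omega(Z,Z')+\omega(Z',Z)=0$.
\end{proof}

\begin{proposition}\label{prop: rank two}
Let $A$ be $E$-finite with $n=2$. Then $\tors{A}$ is finite, and the walls $(\Theta_B,[B],c_B)$ of the stable modules $B$ form a consistent positive diagram.
\end{proposition}
\begin{proof}
Suppose first that $\omega=0$. The fan is finite by Corollary~\ref{cor: symmetric}. By Lemma~\ref{lem: dagger} and \eqref{weight}, the map $\theta\mapsto-\theta$ preserves the fan and the weights of its rays. The group $G_N$ is abelian, and a loop around the origin crosses opposite rays with opposite signs. So the diagram is consistent.

Now let $\omega\ne0$. We have $\ext(S_i,S_j)\le1$ for $i\ne j$. Otherwise infinitely many modules would be stable for $[P_i]-[P_j]$, contradicting Theorem~\ref{thm: reduction}(1). So we may assume that $\ext(S_1,S_2)=1$ and $\ext(S_2,S_1)=0$. With $x=[S_1]$ and $y=[S_2]$, this means $\omega(y,x)=1$.

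Put $c_i=\dim\End(P_i)$. Then $[P_2]=c_2y$, and there is an exact sequence $0\to R\to P_1\to Y\to0$ with $R\in\filt(S_2)$ and $[Y]=c_1x$. Let $J$ be the injective envelope of $S_2$ in $\filt(S_2)$. It has class $c_2y$, and \eqref{CY} gives
\[c_1c_2=\omega(J,Y)=\ext(Y,J)=\hom(R,J)=\dim R=\hom(P_2,P_1).\]
For all $m,l\ge1$ there is a presilting complex $P_2^l\to P_1^m$, by $E$-finiteness and \cite[Prop.~2.5]{AIR}. The homotopy map $\End(P_1^m)\oplus\End(P_2^l)\to\Hom(P_2^l,P_1^m)$ is then surjective, and it has non-zero kernel. Hence $c_1m^2+c_2l^2>c_1c_2ml$ for all $m,l\geq1$, which forces $c_1c_2\le3$.

Assume that $c_2=1$, and write $c=c_1$. Define $X_{-1}=P_1[1]$, $X_0=P_2$ and $X_{j+2}=X_j^\dagger$, so that $X_1=P_1$. By Lemma~\ref{lem: dagger}, each $X_j$ is indecomposable and each $X_j\oplus X_{j+1}$ is silting.

Encode the class $m[P_1]-l[P_2]$ as $(m,l)$. As $P_2$ is simple, an indecomposable complex $P_2^l\to P_1^m$ with $m>0$ has injective differential. Its cokernel thus has class $cmx+(cm-l)y$, and this formula also holds for $X_0$. So $\dagger$ acts on these complexes by $(m,l)\mapsto((c-1)m-l,\,cm-l)$. The first column below lists the classes of $X_2,X_3,\dots$ up to the last one before $[P_2[1]]=(0,1)$.
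\[\begin{array}{c|l|l|l}
c&\text{rays}&\text{classes of stable modules}&\text{weights}\\\hline
1&(1,1)&x+y&1\\
2&(1,1),\ (1,2)&x+y,\ 2x+y&2,\ 1\\
3&(1,1),\ (2,3),\ (1,2),\ (1,3)&x+y,\ 3x+2y,\ 2x+y,\ 3x+y&3,\ 1,\ 3,\ 1
\end{array}\]
These rays subdivide the quadrant $\theta(x)\ge0\ge\theta(y)$ into maximal cones. The other three quadrants are maximal cones themselves, so the fan is finite.

By \eqref{weight}, the class attached to a ray is its primitive normal vector, and the weight of the ray of $X_j$ is $\varepsilon(X_{j-1},X_{j+1})$. This weight has period two in $j$ by Lemma~\ref{lem: dagger}. It equals $c_{S_1}=c$ for $j=0$ and $c_{S_2}=1$ for $j=1$. This justifies the rest of the table. Consistency now amounts to the identities
\begin{align*}
\E(y)\E(x)&=\E(x)\E(x+y)\E(y),\\
\E(y)\E(x)^2&=\E(x)^2\E(2x+y)\E(x+y)^2\E(y),\\
\E(y)\E(x)^3&=\E(x)^3\E(3x+y)\E(2x+y)^3\E(3x+2y)\E(x+y)^3\E(y).
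\end{align*}
The first is \eqref{pentagon}. Each of the others follows from its predecessor on multiplying by $\E(x)$ on the right and reordering with \eqref{pentagon}.

The case $c_1=1$ follows by passing to $A^{\mathrm{op}}$. Duality keeps classes and weights and changes the signs of $\theta$ and $\omega$. So the required identities are the mirror images of those above, and they follow from \eqref{pentagon} in the same way.
\end{proof}

\section{The brick-Brauer--Thrall conjectures}

We now assemble the local models into one diagram and compare it with the cluster scattering diagram of $Q_A$.

\begin{theorem}\label{thm: main}
Let $A$ be numerically Calabi--Yau and $E$-finite. Then $\tors{A}$ is finite and $Q_A$ has finite type. Moreover, $\Supp(\pi_1g_{Q_A})=\{\theta\in M_\R\mid\W_\theta\ne0\}$.
\end{theorem}
\begin{proof}
We argue by induction on $n$ and write $Q=Q_A$. For $n\le2$ we already know that $\tors{A}$ is finite. For $n\ge3$, the induction hypothesis applies to every $A_U$ with $U\ne0$. So Theorem~\ref{thm: reduction} gives the following.
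\begin{itemize}
\item[$(*)$] Every rational point of $M_\R$, except possibly the origin when $n\ge3$, has a neighbourhood which is covered by the $g$-vector fan and meets only finitely many of its cones.
\end{itemize}

\emph{Step 1: the stable modules define a positive diagram.} Let $d\in N^+$. By $(*)$, any non-empty open subset of $d^\perp$ contains a general point $\theta$ which lies in the fan. The smallest cone containing $\theta$ is rational, so it has dimension at least $n-1$. Thus $\W_\theta$ is either zero, or of the form $\filt(B)$ for a module $B$ with primitive class and a well-defined weight.

Apply this to the relative interior of $\Theta_B$. We see that every stable module $B$ has a weight and is determined by $\Theta_B$. The cone $\Theta_B$ depends only on the set of classes of submodules of $B$. So each class contains finitely many stable modules, and the walls $(\Theta_B,[B],c_B)$ form a positive diagram $\DD_A$.

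\emph{Step 2: $\DD_A$ is consistent.} This is clear for $n=1$, and it is Proposition~\ref{prop: rank two} for $n=2$. Let $n\ge3$ and fix $m$. The walls of degree at most $m$ are unions of faces of the arrangement $\{e^\perp\mid e\in N^+,\ |e|\le m\}$. It therefore suffices to check one small loop around each face of codimension two.

Such a face has a non-zero rational point in its relative interior. By $(*)$, a nearby point $\theta$ of the face lies in the relative interior of a cone $C(U)$ with $|U|\ge n-2$. We apply Theorem~\ref{thm: reduction}(2). If $|U|=n$, there are no walls near $\theta$. If $|U|=n-1$, there is a single wall, which is locally a whole hyperplane. If $|U|=n-2$, the walls near $\theta$ and their weights are those of $A_U$. The map $K_0(\W_\theta)\to N$ preserves the forms \eqref{CY}, so the product along the loop is trivial by Proposition~\ref{prop: rank two}.

\emph{Step 3: the element $g$ of $\DD_A$ is $\pi_1g_Q$.} Let $d$ be primitive. By Step 1, either $\W_d=0$, or $\W_d=\filt(B)$ with $[B]=d$ and $c_B=r_d$. In both cases, Proposition~\ref{prop: attractor}(2) shows that $g_0^\theta=\E(d)^{r_d}$ for all general $\theta\in\OO_d$. By Lemma~\ref{lem: initial} and Theorem~\ref{thm: GHKK}(1),
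\[\ini(g)=\sum_dr_d\log\E(d)=\ini(\pi_1g_Q),\]
and so $g=\pi_1g_Q$. Lemma~\ref{lem: support} now yields
\begin{equation}\label{section}
\{\theta\mid\W_\theta\ne0\}=\Supp(g)=V\cap\Supp(g_Q).
\end{equation}

\emph{Step 4: $Q$ has finite type.} Suppose not. By Theorem~\ref{thm: FZ}, there are $Q'$, $(e'_i)$ and $T$ as in Theorem~\ref{thm: GHKK}(2) with $|\omega(e_1',e_2')|\ge2$. Since $V$ contains every $\alpha_e$, the map $T$ restricts to a piecewise linear homeomorphism of $V$. It has finitely many domains of linearity, permutes the rational points and fixes the origin.

Consider $\rho\colon V\to\R^2$, $\theta\mapsto(\theta(e_1'),\theta(e_2'))$. This map is surjective, as it sends $\alpha_{e_1'},\alpha_{e_2'}$ to a basis. By Theorem~\ref{thm: GHKK}(4) and the remark on subquivers, $V\cap\Supp(g_{Q'})$ contains the preimages under $\rho$ of infinitely many rays. These are distinct half-hyperplanes in $V$ with common boundary $\ker\rho$.

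Choose a rational point $\eta\in\ker\rho$, non-zero if $n\ge3$. By $(*)$ and \eqref{section}, the set $V\cap\Supp(g_Q)$ lies in finitely many hyperplanes near $T^{-1}\eta$. Applying $T$, the same holds for $V\cap\Supp(g_{Q'})$ near $\eta$. This is a contradiction.

\emph{Step 5: $\tors{A}$ is finite.} By Step 4, $\Supp(g_Q)$ lies in finitely many hyperplanes $e^\perp$ with $e\in(\Z^I)^+$. None of these contains $V$, since $\pi e\ne0$. By \eqref{section}, the facets of all maximal cones of the $g$-vector fan lie in finitely many hyperplanes of $M_\R$. So the fan is finite.
\end{proof}

\begin{corollary}\label{cor: A}
The conditions {\rm(a)--(e)} of Theorem A are equivalent.
\end{corollary}
\begin{proof}
The mutable points of a maximal rigid set correspond to the arrows of the Hasse quiver of $\tors{A}$ incident with its torsion pair \cite{ALS2}. So (a) implies all the other conditions, and (b) implies (a) by Theorem~\ref{thm: main}.

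If (b) fails, then \cite[Thm.~A]{MP} provides infinitely many modules of one class which are stable for a common $\theta$. They form a semibrick, so (c) and (d) fail. The torsion class generated by a semibrick has one lower cover for each of its bricks \cite{AP}, so (e) fails as well.
\end{proof}

\section{Unfolding mutation}

Without $E$-finiteness, stable modules may vary in families and the diagram $\DD_A$ is not available. Over $\C$ we can replace it by Joyce's invariants, whose construction needs exactly the identity \eqref{CY}.

\begin{theorem}[{\cite[II, Thm.~6.12; III, Thm.~8.7; IV, \S6.5]{Joy}}]\label{thm: Joyce}
Let $k=\C$. There is an element $g_A\in G_N$ such that, for all $\theta$ and $e$ with $\theta(e)=0$, the coefficient of $z^e$ in $\log(g_A)^\theta_0$ has the following properties.
\begin{enumerate}
\item It vanishes if there is no $\theta$-semistable module of class $e$.
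\item If all $\theta$-semistable modules of class $e$ are stable, it is the Euler characteristic of their moduli space.
\item It can be computed over the quotient of $A$ by the idempotents outside the support of $e$.
\end{enumerate}
\end{theorem}

Here $\log g_A$ is the image of $\log1_{\md{A}}$ under Joyce's Lie algebra homomorphism. The factorisation of $g_A$ comes from the Hall algebra identity $1_{\md{A}}=1_{\T_\theta}*1_{\W_\theta}*1_{\F_\theta}$, as in \cite{Bri}.

For primitive $d$, the \textbf{wall function} of $\exp\sum_jb_jz^{jd}$ is the power series $\exp\sum_jjb_ju^j$. It determines the element and is multiplicative. The wall function of $\E(md)$ is $(1+u^m)^m$. The next lemma uses the framing argument of \cite{Bri}.

\begin{lemma}\label{lem: polynomial}
Let $k=\C$, and let $\theta\in d^\perp$ be general such that $\W_\theta$ has a projective generator. Then the wall function $f$ of $h=(g_A)_0^\theta$ is a polynomial, which is non-constant if $\W_\theta\ne0$. For $\theta\in\OO_d$, it has degree $r_d$.
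\end{lemma}
\begin{proof}
Let $P$ be a projective module with $p=[P](d)>0$. Consider the one-point extension $A[P]$, whose modules are triples $\widehat X=(F,X,F\to\Hom(P,X))$ with $F$ a vector space. As $P$ is projective, there is an exact sequence
\begin{multline*}
0\to\Hom(\widehat X,\widehat X')\to\Hom_k(F,F')\oplus\Hom(X,X')\to\Hom_k(F,\Hom(P,X'))\\
\to\Ext^1(\widehat X,\widehat X')\to\Ext^1(X,X')\to0.
\end{multline*}
So $A[P]$ is numerically Calabi--Yau, and the class $s$ of the new simple module satisfies $\omega(d,s)=p$.

Extend $\theta$ by $\theta(s)=0$, and work modulo the terms in which $s$ occurs at least twice. By Theorem~\ref{thm: Joyce}(3), we can write
\[(g_{A[P]})_0^\theta=\exp\Big(\sum_ja_jz^{s+jd}\Big)\,h=h\,\exp\Big(\sum_jb_jz^{s+jd}\Big).\]
Take $\eta$ close to $\theta$ with $\eta(s+jd)=0$. By \eqref{local}, the coefficient of $z^{s+jd}$ in $\log(g_{A[P]})_0^\eta$ is $a_j$ if $\eta(d)<0$, and it is $b_j$ if $\eta(d)>0$.

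If $\eta(d)>0$ and $j>0$, the submodule $(0,X)$ destabilises every module of class $s+jd$. Hence $b_0=1$ and $b_j=0$ for $j>0$. Computing the conjugate of $z^s$ by $h$, we find
\[\sum_ja_ju^j=f(u)^p.\]
If $\eta(d)<0$, the semistable modules of class $s+jd$ are given by the maps $P\to X$, with $X\in\W_\theta$ of class $jd$, which factor through no proper subobject of $X$ in $\W_\theta$. They are all stable. They correspond to the quotients of class $jd$ of the projective object $P'$ which represents $\Hom(P,-)$ on $\W_\theta$.

Write $[P']=qd$. Then $a_q=1$ and $a_j=0$ for $j>q$, so $f^p$ is a polynomial of degree $q$. The possible values of $p$ have greatest common divisor $1$. Hence $f$ is a rational function with a polynomial power, and thus a polynomial. If $\W_\theta\neq0$, then $q>0$. The last claim follows from \eqref{rep}.
\end{proof}

\begin{theorem}\label{thm: unfolding}
Let $A$ be numerically Calabi--Yau, and assume that $k=\C$ or that $\tors{A}$ is finite.
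\begin{enumerate}
\item Let $C$ be a maximal cone of the $g$-vector fan which is reached from $C(A)$ by mutations. Then $C=V\cap\widetilde C$ for a cluster chamber $\widetilde C$ of $Q_A$ whose interior meets $V$. Crossing a facet of $C$ changes $\widetilde C$ by mutations at a set of pairwise non-adjacent vertices.
\item The lattice $\tors{A}$ is finite if and only if $Q_A$ has finite type.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $Q=Q_A$. We first find a character $t$ such that $g=\pi_tg_Q$ has the following property.
\begin{itemize}
\item[$(**)$] The factor $g_0^\theta$ is trivial in the interior of each maximal cone of the $g$-vector fan, and non-trivial at the general points of its facets.
\end{itemize}
If $\tors{A}$ is finite, take $t=1$ and use Theorem~\ref{thm: main}.

If $k=\C$, let $\theta\in\OO_d$ be general. The proof of Lemma~\ref{lem: polynomial} computes the wall function of $(g_A)^\theta_0$ from $\W_d$ alone, so it is independent of $\theta$. Write it as $\prod_{j=1}^{r_d}(1+t_{d,j}u)$ with $t_{d,j}\in\C^\times$, and set $t(e_{(d,j)})=t_{d,j}$. By Lemma~\ref{lem: initial}, the elements $g_A$ and $\pi_tg_Q$ have the same initial datum, so they are equal. Then $(**)$ follows from Theorem~\ref{thm: reduction}(1), Theorem~\ref{thm: Joyce}(1) and Lemma~\ref{lem: polynomial}.

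(1) Let $\widetilde C$ be a cluster chamber whose interior meets $V$, with $c$-vectors $\gamma_i$. By Theorem~\ref{thm: GHKK}(3) and Lemma~\ref{lem: initial}(3), the factor $g_0^\theta$ is trivial in the interior of $V\cap\widetilde C$.

Now let $\theta$ be a general point of a facet of $V\cap\widetilde C$, lying in $d^\perp$ with $d$ primitive. Put $J=\{j\mid\theta(\pi\gamma_j)=0\}$. For $j\in J$ we have $\pi\gamma_j^+=m_jd$ with $m_j\ge1$. Hence $\omega(\gamma_i,\gamma_j)=0$ for $i,j\in J$, that is, the vertices in $J$ are pairwise non-adjacent.

The $2^{|J|}$ chambers obtained by mutating at the subsets of $J$ therefore cover a neighbourhood of $\pi^*\theta$. By Theorem~\ref{thm: GHKK}(3), the middle factor of $g_Q$ at this point is $\prod_{j\in J}\E(\gamma_j^+)$. So $g_0^\theta$ has the non-constant wall function
\[\prod_{j\in J}\big(1+t(\gamma_j^+)u^{m_j}\big)^{m_j}.\]
On crossing the facet inside $V$, every $\gamma_j$ with $j\in J$ changes sign. We thus enter the interior of the chamber $\widetilde C'$ obtained by mutating at all of $J$.

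We have shown that $V\cap\widetilde C$ has the property described in $(**)$. Two full-dimensional cones with this property coincide as soon as their interiors meet, because neither has a facet meeting the interior of the other.

The claim now follows by induction on the number of mutations. The cone $C(A)$ is the intersection of $V$ with the positive orthant. If $C=V\cap\widetilde C$ and $C'$ is the neighbour of $C$ across a facet, then the interiors of $C'$ and $V\cap\widetilde C'$ meet, so $C'=V\cap\widetilde C'$.

(2) If $\tors{A}$ is finite, then $Q$ has finite type by Theorem~\ref{thm: main}. Conversely, if $Q$ has finite type, then (1) shows that the component of $A$ in the exchange graph is finite. By \cite[Cor.~2.38]{AIR} it is the whole graph, so $\tors{A}$ is finite.
\end{proof}

We close with an example in which the attractor quiver has a vertex that is not a simple module.

\begin{example}
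Let $k=\C$. Take the quiver with arrows $a\colon1\to2$, $b\colon2\to1$ and $c\colon2\to3$, with potential $(ab)^2$. Its Jacobian algebra is given by the relations $aba=0=bab$.

A non-simple stable module of class $d$ with $d_3>0$ has $d_2>0$ and contains $S_3$. As $\alpha_d(S_3)=d_2$, it is not semistable near its attractor point. The remaining stable modules are the three simple modules and the two uniserial modules of class $(1,1,0)$, and they have no self-extensions. So $Q_A$ consists of the isolated vertex $(1,0,0)$ and the quiver
\[(0,1,0)\longrightarrow(0,0,1)\longleftarrow(1,1,0).\]
Hence $\tors{A}$ is finite, and the $g$-vector fan of $A$ is a hyperplane section of a cluster fan of type $A_1\times A_3$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AIR} T.~Adachi, O.~Iyama and I.~Reiten. $\tau$-tilting theory. \emph{Compos. Math.} 150 (2014), 415--452.

\bibitem{Ami} C.~Amiot. Cluster categories for algebras of global dimension 2 and quivers with potential. \emph{Ann. Inst. Fourier} 59 (2009), 2525--2590.

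\bibitem{ALS1} L.~Angeleri H\"ugel, R.~Laking and F.~Sentieri. Torsion pairs via the Ziegler spectrum. Preprint, 2024.

\bibitem{ALS2} L.~Angeleri H\"ugel, R.~Laking and F.~Sentieri. Mutation of torsion pairs for finite-dimensional algebras. arXiv:2602.15798.

\bibitem{Asa21} S.~Asai. The wall-chamber structures of the real Grothendieck groups. \emph{Adv. Math.} 381 (2021), 107615.

\bibitem{Asa26} S.~Asai. Bicompact torsion classes and conjectures on brick infinite algebras. arXiv:2604.04505.

\bibitem{AP} S.~Asai and C.~Pfeifer. Wide subcategories and lattices of torsion classes. \emph{Algebr. Represent. Theory} 25 (2022), 1611--1629.

\bibitem{Aug} J.~August. The tilting theory of contraction algebras. \emph{Adv. Math.} 374 (2020), 107372.

\bibitem{Bri} T.~Bridgeland. Scattering diagrams, Hall algebras and stability conditions. \emph{Algebr. Geom.} 4 (2017), 523--561.

\bibitem{BST} T.~Br\"ustle, D.~Smith and H.~Treffinger. Wall and chamber structure for finite-dimensional algebras. \emph{Adv. Math.} 354 (2019), 106746.

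\bibitem{BIRS} A.~B.~Buan, O.~Iyama, I.~Reiten and J.~Scott. Cluster structures for 2-Calabi--Yau categories and unipotent groups. \emph{Compos. Math.} 145 (2009), 1035--1079.

\bibitem{Dav} B.~Davison. Refined invariants of finite-dimensional Jacobi algebras. Preprint, 2019.

\bibitem{Dem} L.~Demonet. \emph{Combinatorics of mutations in representation theory}. Habilitation thesis, 2017.

\bibitem{DIJ} L.~Demonet, O.~Iyama and G.~Jasso. $\tau$-tilting finite algebras, bricks, and $g$-vectors. \emph{Int. Math. Res. Not.} (2019), 852--892.

\bibitem{DWZ} H.~Derksen, J.~Weyman and A.~Zelevinsky. Quivers with potentials and their representations II. \emph{J. Amer. Math. Soc.} 23 (2010), 749--790.

\bibitem{Eno} H.~Enomoto. Monobrick, a uniform approach to torsion-free classes and wide subcategories. \emph{Adv. Math.} 393 (2021), 108113.

\bibitem{FZ} S.~Fomin and A.~Zelevinsky. Cluster algebras II: Finite type classification. \emph{Invent. Math.} 154 (2003), 63--121.

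\bibitem{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich. Canonical bases for cluster algebras. \emph{J. Amer. Math. Soc.} 31 (2018), 497--608.

\bibitem{HY} M.~Haerizadeh and T.~Yurikusa. Finite-dimensional Jacobian algebras: finiteness and tameness. Preprint, 2025.

\bibitem{Jas} G.~Jasso. Reduction of $\tau$-tilting modules and torsion pairs. \emph{Int. Math. Res. Not.} (2015), 7190--7237.

\bibitem{Joy} D.~Joyce. Configurations in abelian categories II, III, IV. \emph{Adv. Math.} 210 (2007), 635--706; 215 (2007), 153--219; 217 (2008), 125--204.

\bibitem{KS} M.~Kontsevich and Y.~Soibelman. Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry. In \emph{Homological mirror symmetry and tropical geometry}, 197--308. Springer, 2014.

\bibitem{LM} D.~Labardini-Fragoso and L.~Mou. Gentle algebras arising from surfaces with orbifold points of order 3, Part I: scattering diagrams. \emph{Algebr. Represent. Theory} 27 (2024).

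\bibitem{Mou} K.~Mousavand. $\tau$-tilting finiteness of non-distributive algebras and their module varieties. arXiv:1910.02251.

\bibitem{MP} K.~Mousavand and C.~Paquette. A proof of the second brick-Brauer--Thrall conjecture for $E$-infinite algebras. arXiv:2609.31417.

\bibitem{Pal} Y.~Palu. Cluster characters for 2-Calabi--Yau triangulated categories. \emph{Ann. Inst. Fourier} 58 (2008), 2221--2248.

\bibitem{Sch} K.~Schlegel. Infinite $\tau$-tilting theory. arXiv:2606.23297.

\bibitem{STV} S.~Schroll, H.~Treffinger and Y.~Valdivieso. On band modules and $\tau$-tilting finiteness. \emph{Math. Z.} 299 (2021), 2405--2417.

\end{thebibliography}

\end{document}
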